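\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hR}{\widehat{\mathbb{R}}^n}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tY}{\widetilde{\mathcal{Y}}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Min}{\operatorname{Min}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\title[Fractal singular sets for real analytic integrands]{Kleinian limit sets as singular sets of minimizers of real analytic integrands}
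\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the limit set of a convex cocompact Kleinian group in $\R^n$ is the singular set of a Lipschitz minimizer of a real analytic, uniformly convex integral $\int F(Du)$ if and only if its Hausdorff dimension is less than $n-2$. The same sets are singular sets of integral currents minimizing real analytic, constant coefficient elliptic integrands arbitrarily $C^1$-close to area. In particular, analyticity does not improve the classical dimension bound in the vectorial case of Hilbert's nineteenth problem.
\end{abstract}
\maketitle

\section{Introduction}
Almgren asked whether an area-minimizing current can have a singular set of non-integer Hausdorff dimension \cite[Problem 5.4]{GMT}. For smooth metrics the answer is yes, by Liu \cite{ZLa} in higher codimension and by Simon \cite{LSfr} and Liu \cite{ZLs} for hypersurfaces. These constructions encode a closed set as the zero set of a smooth function, so they cannot be carried out with real analytic data. Liu lists the analytic case as open \cite{ZLs}.
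\begin{ques}\label{q}
Can a minimizer of an elliptic variational problem with real analytic, constant coefficients have a fractal singular set? If so, which sets and which dimensions occur?
\end{ques}
For area, the unique continuation theorem of Sz\'ekelyhidi \cite{Sz} points to a negative answer, and Halavati and Spolaor \cite{HS} conjecture that their example of accumulating singular points has no analytic counterpart. We show that the answer is positive in the classical setting of Hilbert's nineteenth problem for systems, and we determine all possible dimensions.

Call $F:\R^{m\times n}\to\R$ a \emph{regular integrand} if $F$ is real analytic on all of $\R^{m\times n}$ and $C^{-1}I\le D^2F\le CI$ for some $C$. A map $u:\R^n\to\R^m$ is a \emph{minimizer} if it minimizes $\int F(Du)$ on every ball subject to its own boundary values. Its singular set $\sing u$ is the complement of the largest open set on which $u$ is $C^1$.

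\begin{thm}\label{thmm}
Let $n\ge3$ and let $\Lambda\subset\R^n$ be the limit set of an infinite convex cocompact group of M\"obius transformations of $\R^n\cup\{\infty\}$. The following are equivalent.
\begin{enumerate}
\item $\dim_H\Lambda<n-2$.
\item There are an integer $m$, a regular integrand $F$ on $\R^{m\times n}$ and a Lipschitz minimizer $u:\R^n\to\R^m$ with $\sing u=\Lambda$.
\end{enumerate}
\end{thm}
Thus Cantor sets of every dimension in $(0,1)$ occur in $\R^3$. Jordan curves of dimension greater than one occur in $\R^4$, as limit sets of quasi-Fuchsian groups \cite{Bo}.

There is a parallel statement for currents. A norm $\Psi$ on $\bigwedge_n\R^{n+m}$ is \emph{$C$-elliptic} if its Hessian at each unit vector $\zeta$, restricted to $\zeta^\perp$, lies between $C^{-1}I$ and $CI$. The functional $T\mapsto\int\Psi(\vec T)\,d\|T\|$ is then elliptic in Almgren's sense \cite[5.1.2]{HF}. The Euclidean norm gives area.

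\begin{thm}\label{thmc}
Let $\Lambda$ be as in Theorem \ref{thmm}, with $\dim_H\Lambda<n-2$. There are $m$ and $C$ such that for every $\e>0$ there exist
\begin{itemize}
\item a $C$-elliptic norm $\Psi$ on $\bigwedge_n\R^{n+m}$, real analytic away from $0$, with $\|\Psi-1\|_{C^1}<\e$ on the unit sphere,
\item an entire Lipschitz graph $T\subset\R^{n+m}$ that minimizes $\Psi$ among integral currents and has singular set $\Lambda\times\{0\}$.
\end{itemize}
\end{thm}

\begin{thm}\label{thmd}
Let $n\ge3$. The Hausdorff dimensions of the nonempty singular sets of Lipschitz minimizers of regular integrands on $\R^n$ are exactly the numbers in $[0,n-2)$. Each of these numbers is also the dimension of the singular set of a minimizing graph for a norm as in Theorem \ref{thmc}.
\end{thm}
We do not answer Question \ref{q} for the area integrand itself. See Section \ref{secdisc}.

The implication $(2)\Rightarrow(1)$ is classical partial regularity \cite{Gi}. Singular minimizers were first found by Ne\v cas \cite{Ne}. Later examples include those of Hao, Leonardi and Ne\v cas \cite{HLN}, with a real analytic integrand, of \v Sver\'ak and Yan \cite{SY}, and of Mooney and Savin \cite{MS}. All of these are homogeneous with one singular point, and adding dummy variables gives linear subspaces of dimension at most $n-3$. For large singular sets produced by rough, position dependent coefficients see \cite{JMS,BDS}.

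\subsection{Sketch of proof}
We start from the method of \v Sver\'ak and Yan \cite{SY}. Suppose that $Du$ takes values in a compact submanifold $\cK\subset\R^{m\times n}$, and that a quadratic null Lagrangian $L$ satisfies
\begin{equation}\label{eqsp}
L(X-Y)\ge|X-Y|^2\quad\text{for all }X,Y\in\cK .
\end{equation}
Then $u$ minimizes a uniformly convex $F$ that agrees with $L$ to first order along $\cK$. If $\cK$ is real analytic and has no boundary, then $F$ can be taken real analytic.

The first task is to find a map with a fractal singular set whose gradient stays in such a $\cK$. We consider all M\"obius images of $\Lambda$ at once, each with a marked point in its complement. Modulo the group and dilations, they compactify to a closed real analytic manifold $\cY$. Each section $U$ of a certain vector bundle over $\cY$ gives a Lipschitz map $u$ whose gradient factors through a map $DU:\cY\to\R^{m\times n}$. Producing singular solutions from the compact quotient of a domain of discontinuity is familiar from the Yamabe equation \cite{ScY}. Our equation, however, is not conformally invariant.

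The second task, which is the main one, is to choose $U$ and $L$ so that \eqref{eqsp} holds. Oscillating components, in the spirit of Nash \cite{Na}, create positivity at a chosen place. Since $L$ is a divergence, they also create negativity, which we carry away along straight rays. We move it from distance $\rho$ from the singular set to distance $N\rho$. Measured at the new scale, its mass is $O(N^{\delta-n})$, where $\delta$ bounds the dimension of $\Lambda$, and its frequency has grown by a factor $O(N)$. The total cost is $O(N^{\delta+2-n})$, which is small when $\delta<n-2$.

\subsection{Overview of the paper}
Section \ref{secprelim} contains notation and standard facts. Section \ref{secspace} constructs $\cY$ and proves the estimates we need on it. Section \ref{sectr} carries out the transport along rays, and Section \ref{secpos} deduces \eqref{eqsp}. The integrands are built in Section \ref{secint}, and the theorems are proved in Section \ref{secwrap}. Section \ref{secdisc} lists what remains open.

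\section{Preliminaries}\label{secprelim}
\subsection{Notation conventions}
Let $\hR=\R^n\cup\{\infty\}$ with the chordal metric, and let $G$ be its full M\"obius group. The group in Theorem \ref{thmm} is $\Gamma\subset G$, and $\Omega=\hR\setminus\Lambda$. Through Section \ref{secpos} we assume $\dim_H\Lambda<n-2$ and fix $\delta$ with
\[
\dim_H\Lambda<\delta<n-2 .
\]
The letters $c,C$ denote positive constants that may change from line to line, and $a\approx b$ means $cb\le a\le Cb$.

\subsection{Kleinian groups}
\begin{fact}\label{fctk}
\begin{enumerate}
\item $\Gamma$ acts properly discontinuously on $\Omega$ with compact quotient. The set $\Lambda$ has at least two points, and every orbit in $\Omega$ accumulates at every point of $\Lambda$.
\item $\Gamma$ has a torsion-free subgroup of finite index, which is convex cocompact with the same limit set.
\item For $0<r\le R$, the part of $\Lambda$ in any chordal ball of radius $R$ can be covered by $C(R/r)^\delta$ chordal balls of radius $r$.
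\end{enumerate}
\end{fact}
For (1) and Selberg's lemma (2) see \cite{Ra}. Item (3) is trivial if $\Lambda$ has two points. Otherwise it follows from Sullivan's theorem that $\Lambda$ is Ahlfors regular \cite{Su}. From now on $\Gamma$ is torsion-free, so that it acts freely on $\Omega$.

\begin{lem}\label{lemvol}
Let $K\subset\R^n$ be a single point or a set $g^{-1}(\Lambda)\cap\R^n$ with $g\in G$. For every Euclidean ball $B_R$ of radius $R$ and every $r>0$,
\[
\big|\{h\in B_R:\dist(h,K)\le r\}\big|\le C(r/R)^{n-\delta}R^n,
\]
with $C$ independent of $g$.
\end{lem}
\begin{proof}
We may assume $r\le R$, and it suffices to cover $K\cap B_{2R}$ by $C(R/r)^\delta$ balls of radius $r$. Every $g$ is a similarity of $\R^n$ followed by a chordal isometry, so we may assume that $K$ satisfies Fact \ref{fctk}(3).

On $A_j=\{2^j\le1+|y|\le2^{j+1}\}$, $j\ge0$, the chordal metric is comparable to $4^{-j}$ times the Euclidean one. This proves the claim if $B_{2R}$ meets at most three of the $A_j$. Otherwise $B_{2R}$ meets only those with $2^j\le CR$. The $A_j$ with $2^j\le r$ lie in one ball of radius $2r$. For each of the others, $K\cap A_j$ is covered by $C(2^j/r)^\delta$ balls. Since $\delta>0$, summing over $j$ gives the claim.
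\end{proof}

\subsection{Null Lagrangians}
By a \emph{null Lagrangian} we mean a linear combination $L$ of the $2\times2$ minors on $\R^{m\times n}$. Symmetry of second derivatives and mollification give the following.
\begin{fact}\label{fctnl}
For every Lipschitz map $u:\R^n\to\R^m$, the rows of $DL(Du)$ are divergence-free in the sense of distributions.
\end{fact}

\subsection{Analytic approximation}
\begin{fact}\label{fctan}
\begin{enumerate}
\item Smooth sections of a real analytic vector bundle over a compact real analytic manifold can be approximated in $C^3$ by real analytic sections.
\item Let $S\subset\R^M$ be a compact real analytic submanifold without boundary. Let $f$ be smooth on $\R^M$ and real analytic near $S$. For every $\e>0$ there is a real analytic $\tilde f$ on $\R^M$ with $\|\tilde f-f\|_{C^2(\R^M)}<\e$, such that $\tilde f=f$ and $D\tilde f=Df$ on $S$.
\end{enumerate}
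\end{fact}
\begin{proof}
Item (1) is a standard consequence of Grauert's embedding theorem \cite{Gr}. For (2), the ideal sheaf $\mathcal I$ of $S$ is coherent, so Cartan's Theorems A and B apply \cite{Ca}. They give a real analytic $f_0$ on $\R^M$ with $f-f_0\in\mathcal I^2$ along $S$. They also give real analytic functions $g_1,\dots,g_r$ on $\R^M$ with common zero set $S$ that generate $\mathcal I$ along $S$. By a partition of unity, $f-f_0=\sum g_ig_jh_{ij}$ with $h_{ij}$ smooth. Now approximate each $h_{ij}$ by a real analytic function in the strong $C^2$ topology \cite{Wh}.
\end{proof}

\section{The manifold $\cY$ and key estimates}\label{secspace}
\subsection{Construction}
Let $P\subset G$ be the group of maps $\pi(y)=ay+b$ with $a>0$ and $b\in\R^n$. It acts linearly on vectors $w=(x,s)\in\R^n\times\R$ by
\begin{equation}\label{eqact}
\pi(x,s)=\Big(x+\frac{s}{a}b,\ \frac{s}{a}\Big),\qquad \pi^{-1}(x,s)=(x-sb,\ as).
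\end{equation}
The map $(x,s)\mapsto x/s$ from $\R^{n+1}\setminus\{0\}$ to $\hR$, with $x/0=\infty$, is real analytic and $P$-equivariant.

\begin{defn}
Let $\cZ$ be the quotient of $G\times(\R^{n+1}\setminus\{0\})$ by the relation $(g\pi,w)\sim(g,\pi w)$, $\pi\in P$. Write $[g,x,s]$ for its points and put $\xi[g,x,s]=g(x/s)\in\hR$. Define
\[
\cX=\xi^{-1}(\Omega),\qquad \tY=\cX/\R_{>0},\qquad \cY=\Gamma\backslash\tY .
\]
Here $\R_{>0}$ acts by dilating $w$, and $\Gamma$ acts by multiplying $g$ on the left.
\end{defn}
The Iwasawa decomposition $G=O(n+1)P$ gives real analytic coordinates
\begin{equation}\label{eqco}
\cZ\cong O(n+1)\times(\R^{n+1}\setminus\{0\}).
\end{equation}
In particular $\cZ/\R_{>0}$ is compact, so $\xi:\tY\to\Omega$ is proper. It is also $\Gamma$-equivariant. By Fact \ref{fctk}, $\cY$ is a compact real analytic manifold without boundary and $\tY\to\cY$ is a covering.

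By \eqref{eqact}, the translations
\[
\tau_h[g,x,s]=[g,x,s]+h=[g,x+h,s],\qquad h\in\R^n,
\]
are well defined whenever $(x+h,s)\ne0$, and they commute with $\Gamma$. Let $D_1,\dots,D_n$ be their generators, $D=(D_1,\dots,D_n)$ and $D_e=\sum e_iD_i$.

A function on $\cX$ has \emph{degree} $d$ if it is homogeneous of degree $d$ under dilations. Each $D_i$ lowers the degree by one. Hence a $\Gamma$-invariant map $U:\cX\to\R^m$ of degree one has a gradient
\[
DU:\cY\to\R^{m\times n}.
\]
Such maps $U$ are the sections of a real analytic vector bundle over $\cY$.

Fix a smooth, positive, $\Gamma$-invariant function $\rho$ of degree one, and a Riemannian metric on $\cY$. For $v\in T\cX$, let $|v|$ be the length of its image in $T\cY$, and put $\|v\|=|v|+|d\rho(v)|/\rho$. This norm is invariant under $\Gamma$ and under dilations.

\subsection{Estimates for translations}
For $p=[g,x,s]\in\cX$, let $K_p$ be the set of $h\in\R^n$ for which $p+h$ is not a point of $\cX$. Explicitly,
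\[
K_p=s\big(g^{-1}(\Lambda)\cap\R^n\big)-x\ \text{ if }s\ne0,\qquad K_p=\{-x\}\ \text{ if }s=0 .
\]
Thus Lemma \ref{lemvol} applies to $K_p$, and $K_{p+h}=K_p-h$.

\begin{lem}\label{lemrho}
We have $\rho(p+h)\approx\dist(h,K_p)$ for all $p\in\cX$ and $h\notin K_p$.
\end{lem}
\begin{proof}
It suffices to treat $h=0$. The function $\dist(0,K_p)$ is $\Gamma$-invariant of degree one. It is locally bounded away from zero because $\cX$ is open. It is locally bounded above because, for $k\in O(n+1)$, one of two fixed points of $\Lambda$ is sent by $k^{-1}$ into a fixed Euclidean ball. Now use the compactness of $\cY$.
\end{proof}

The next estimate loses exactly one power of the ratio of scales. This is what leads to the sharp threshold $n-2$.

\begin{lem}\label{lemhol}
Let $p$ and $p'=p+h$ lie in $\cX$, with $|h|+\rho(p)\le C_0\rho(p')$. Then for $v\in T_{p'}\cX$,
\[
\|d\tau_{-h}(v)\|\le C\,\frac{\rho(p')}{\rho(p)}\,\|v\|,
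\]
where $C$ depends on $C_0$ but not on $p$ or $h$.
\end{lem}
\begin{proof}
By continuity we may assume that $p=[g,x,s]$ has $s\neq0$ and $g(\infty)\notin\Lambda$, since such points are dense.

Fix a compact set $\mathcal C\subset\cX$ that lies in $O(n+1)\times S^n$ in the coordinates \eqref{eqco} and maps onto $\cY$. Call a representative $(g,w)$ of a point of $\cX$ \emph{good} if $g=\gamma k$ with $\gamma\in\Gamma$ and $(k,w/|w|)\in\mathcal C$. Every point has one. We claim that a good representative $(g,x,s)$ of $p$ satisfies
\begin{equation}\label{eqgood}
|x|+|s|\approx\rho(p),\qquad \dist(-x,K_p)\le C|s|,\qquad |s|\approx\min\{\rho(p),\diam K_p\}.
\end{equation}
The first relation follows from the compactness of $\mathcal C$. Next, $K_p=s\,k^{-1}(\Lambda)-x$, and $k^{-1}(\Lambda)$ contains two points at a definite chordal distance. This gives the second relation, and also $\diam K_p\ge c|s|$. If $|s|/|x|$ is small, then $k(\infty)$ is close to the compact subset $\xi(\mathcal C)$ of $\Omega$. Then $k^{-1}(\Lambda)$ lies in a fixed ball and $\diam K_p\le C|s|$. If $|s|/|x|$ is not small, then $|s|\ge c\rho(p)$. This proves \eqref{eqgood}.

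Take good representatives $(g,w)=(g,x,s)$ of $p$ and $(g',w')=(g',x',s')$ of $p'$. Then $g=g'\pi$ and $w'=\pi(x+h,s)$ for some $\pi(y)=ay+b$. By \eqref{eqact},
\[
a=s/s',\qquad s'b=x'-x-h .
\]
The sets $K_p$ and $K_{p'}$ have the same diameter $\ell$, so \eqref{eqgood} gives
\[
c\,\rho(p)/\rho(p')\le a\le C .
\]
The hypothesis and \eqref{eqgood} give $|s'b|\le C\rho(p')$. Both $-x$ and $h-x'$ are within $C\ell$ of $K_p$, so also $|s'b|\le C\ell$. Hence $|s'b|\le C|s'|$, that is, $|b|\le C$.

Write $v$ as the velocity at $t=0$ of a curve $[g'e^{tV},w'+t\dot w]$, with $V$ in the Lie algebra of $G$. By invariance and the compactness of $\mathcal C$, the norm $\|v\|$ is comparable to the infimum of $|V|+|\dot w|/\rho(p')$ over all such pairs $(V,\dot w)$. The same holds at $p$ for the representative $(g,w)$. The translate of the curve by $-h$ is
\[
\big[g\,e^{t\operatorname{Ad}(\pi^{-1})V},\ w+t\,\pi^{-1}\dot w\big].
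\]
By \eqref{eqact}, $|\pi^{-1}\dot w|\le C|\dot w|$. The adjoint action of $y\mapsto ay$ is diagonal in a fixed basis, with eigenvalues $a,1,a^{-1}$. That of $y\mapsto y+b$ is bounded. So $|\operatorname{Ad}(\pi^{-1})V|\le C|V|\,\rho(p')/\rho(p)$, and the lemma follows.
\end{proof}

\subsection{Phase functions}
We use the coordinates $(k,w)$ of \eqref{eqco}, and regard $O(n+1)\times S^n$ as a subset of a Euclidean space. Let $B$ be the open unit ball of that space. Both $S^{n-1}$ and $B$ carry their uniform probability measures.

\begin{defn}
For $e\in S^{n-1}$, let $w_e$ be the projection of $w$ orthogonal to $(e,0)$. Where $w_e\ne0$, and for $\lambda\in B$, define
\[
\phi_e(k,w)=\Big(k,\frac{w_e}{|w_e|}\Big),\qquad\theta=\theta_{e,\lambda}=\lambda\cdot\phi_e .
\]
Let $\cO\subset\tY\times S^{n-1}\times B$ be the open set where $w_e\ne0$ and $D\theta\ne0$.
\end{defn}
The phase $\theta$ has degree zero and satisfies $D_e\theta=0$. The conditions defining $\cO$ are therefore preserved by translation in the direction $e$. Note that $\theta$ is not $\Gamma$-invariant.

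\begin{lem}\label{lemph}
\begin{enumerate}
\item If $p\ne q$ in $\tY$, then $\phi_e(p)\ne\phi_e(q)$ for almost every $e$. If $v\in T\tY$ is nonzero, then $d\phi_e(v)\ne0$ for almost every $e$.
\item For every $p$, we have $(p,e,\lambda)\in\cO$ for almost every $(e,\lambda)$.
\item For each compact subset of $\tY$ there is $c>0$ such that, for every tangent vector $v$ at a point of that subset,
\[
1-\cos d\theta_{e,\lambda}(v)\ge c\min\{1,|v|^2\}
\]
on a set of $(e,\lambda)$ of measure at least $\frac12$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\phi_e(p)=\phi_e(q)$, or if one of these is undefined, then $(e,0)$ lies in the span of the $w$-coordinates of $p$ and $q$. If $v=(\dot k,\dot w)$ and $d\phi_e(v)=0$, then $(e,0)$ lies in the span of $w$ and $\dot w$. Since $n\ge3$, a $2$-plane meets $S^{n-1}$ in a null set. This proves (1).

Suppose $w_e\ne0$. The vectors $(h,0)$ with $h\perp e$ are not all parallel to $w_e$, so $D_h\phi_e\neq0$ for some $h$. The $\lambda$ with $D\theta=0$ thus lie in a hyperplane, which proves (2).

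For unit $v$, the measure of $\{e:|d\phi_e(v)|>c\}$ is lower semicontinuous in $v$, and by (1) it increases to $1$ as $c\downarrow0$. By compactness, one value of $c$ makes it at least $\frac34$ for all unit $v$ over the given subset. The one-dimensional marginals of $B$ have bounded density. So, for a small $c$ and every vector $z$, we have $1-\cos(\lambda\cdot z)\ge c\min\{1,|z|^2\}$ on a set of $\lambda$ of measure at least $\frac34$. As $(\frac34)^2>\frac12$, we obtain (3).
\end{proof}

\section{Transport along rays}\label{sectr}
This section is the only place where $\delta<n-2$ is used in full.

\begin{lem}\label{lemtr}
There is a smooth function $A$ on $\cX\times S^{n-1}\times B$ of degree one, whose support modulo dilations is a compact subset of $\cO$, such that for some $c>0$ and all $q\in\cX$, $v\in T_q\cX$,
\begin{align}
H_\infty(q)&:=\sum_{\gamma\in\Gamma}\iint D_eA(\gamma q,e,\lambda)\,de\,d\lambda\ge c,\label{eqh1}\\
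H(q,v)&:=\sum_{\gamma\in\Gamma}\iint D_eA(\gamma q,e,\lambda)\big(1-\cos d\theta_{e,\lambda}(\gamma_*v)\big)\,de\,d\lambda\ge c\min\{1,|v|^2\}.\label{eqh2}
\end{align}
\end{lem}
The sums are locally finite, and $H_\infty$ and $H$ descend to $\cY$ and $T\cY$. The rest of the section proves the lemma.

\subsection{Choice of rays}
Fix a smooth compactly supported $\beta:\tY\to[0,1]$ with $\sum_\gamma\beta\circ\gamma=1$. Let $c_0$ be small and let $N\ge1$ be large. All constants below are independent of $N$.

Consider the open set of $(p,e,\lambda,r)\in\cX\times S^{n-1}\times B\times(1,2)$ such that
\begin{enumerate}
\item[(i)] $(p,e,\lambda)\in\cO$ and $|w_e|>c_0|w|$,
\item[(ii)] $p+te\in\cX$ for $0\le t\le2N\rho(p)$,
\item[(iii)] $\rho\big(p+rN\rho(p)e\big)>c_0N\rho(p)$.
\end{enumerate}
It is invariant under dilations. For fixed $p$, condition (i) fails on a set of measure at most $Cc_0$. Condition (ii) fails on a null set, since the radial projection of $K_p$ has dimension less than $n-1$. Condition (iii) fails on a set of measure at most $Cc_0^{n-\delta}$, by Lemmas \ref{lemvol} and \ref{lemrho}. Fix $c_0$, independently of $N$, so that the three exceptional sets have total measure less than $\frac18$.

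Exhaust the open set by an increasing sequence of cutoff functions. By compactness of $\supp\beta$, we get a smooth function $\mu(p,e,\lambda,r)\in[0,1]$ of degree zero, compactly supported in the open set modulo dilations, with
\begin{equation}\label{eqmu}
\iiint\mu(p,e,\lambda,r)\,de\,d\lambda\,dr\ge\tfrac34\quad\text{for }p\in\supp\beta .
\end{equation}
Extending $\beta$ and $\mu$ by zero, define
\[
M(p,e,\lambda,t)=\beta(p)\int_{t/(N\rho(p))}^\infty\mu(p,e,\lambda,r)\,dr,\qquad
A(q,e,\lambda)=\int_0^\infty M(q-te,e,\lambda,t)\,dt .
\]
Then $A$ is smooth and has degree one. By (i) and (ii), its support is as required. Differentiating along the ray gives
\[
D_eA(q)=M(q,0)+\int_0^\infty(\partial_tM)(q-te,t)\,dt=A^+(q)-A^-(q),
\]
where $A^+(q)=\beta(q)\int\mu(q,e,\lambda,r)\,dr$ and
\[
A^-(q)=\int_0^\infty\beta(p)\,\mu\Big(p,e,\lambda,\frac{t}{N\rho(p)}\Big)\frac{dt}{N\rho(p)},\qquad p=q-te .
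\]

\subsection{The positive part}
By \eqref{eqmu}, $A^+$ contributes at least $\frac34$ to $H_\infty$. Over $\supp\beta$, the function $\int\mu\,dr$ takes values in $[0,1]$ and has mean at least $\frac34$ in $(e,\lambda)$. So its integral over any set of measure $\frac12$ is at least $\frac14$. By Lemma \ref{lemph}(3) and $\sum_\gamma\beta\circ\gamma=1$, the term $A^+$ contributes at least $c\min\{1,|v|^2\}$ to $H$.

\subsection{The negative part}
Suppose that the integrand of $A^-(\gamma q)$ is nonzero at $p=\gamma(q-te)$. Then $N\rho(p)\le t\le2N\rho(p)$. Condition (iii) gives $\rho(q)>c_0N\rho(p)$, and Lemma \ref{lemrho} gives $\rho(q)\le C(\rho(p)+t)$. Therefore
\begin{equation}\label{eqsink}
t\approx N\rho(p)\approx\rho(q),\qquad\dist(-te,K_q)\le C\rho(q)/N .
\end{equation}
These restrictions on $(t,e)$ do not depend on $\gamma$. Use $\mu\le1$ and $\sum_\gamma\beta\circ\gamma=1$, and pass from polar coordinates to $h=-te$. Lemma \ref{lemvol} gives
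\begin{align*}
\sum_\gamma\iint A^-(\gamma q)\,de\,d\lambda
&\le\frac{C}{\rho(q)^n}\,\big|\{|h|\le C\rho(q):\dist(h,K_q)\le C\rho(q)/N\}\big|\\
&\le CN^{\delta-n}.
\end{align*}

It remains to bound the phase. Adding to $v$ a multiple of the generator of dilations changes neither $|v|$ nor $d\theta(\gamma_*v)$, so we may assume $\|v\|=|v|$. Since $\theta$ is invariant under translation along $e$,
\[
d\theta_{\gamma q}(\gamma_*v)=d\theta_p\big(d\tau_{-te}(\gamma_*v)\big).
\]
We have $p\in\supp\beta$ and $|w_e|>c_0|w|$ at $p$, so $d\theta_p$ is bounded. By \eqref{eqsink} and Lemma \ref{lemhol}, $|d\theta(\gamma_*v)|\le CN|v|$. Hence
\[
1-\cos d\theta(\gamma_*v)\le CN^2\min\{1,|v|^2\}.
\]
Altogether,
\[
H_\infty(q)\ge\tfrac34-CN^{\delta-n},\qquad H(q,v)\ge\big(c-CN^{\delta+2-n}\big)\min\{1,|v|^2\}.
\]
Since $\delta<n-2$, taking $N$ large proves Lemma \ref{lemtr}.

\section{Positivity of a null Lagrangian}\label{secpos}
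From now on $N$ and $A$ are fixed, and constants may depend on them. Let $d$ be the Riemannian distance on $\cY$, truncated at $1$. This section proves the following.

\begin{lem}\label{lempos}
There are an integer $m$, a real analytic $\Gamma$-invariant map $U:\cX\to\R^m$ of degree one, and a null Lagrangian $L$, such that $DU:\cY\to\R^{m\times n}$ is an embedding and $\cK=DU(\cY)$ satisfies \eqref{eqsp}.
\end{lem}

\begin{defn}
A \emph{kernel} is a function on $\cY\times\cY$ of the form $L(DU(p)-DU(q))$, where $L$ is a null Lagrangian and $U$ is smooth, $\Gamma$-invariant and of degree one.
\end{defn}
Kernels form a vector space, because we can concatenate the maps $U$ and add the null Lagrangians. Every kernel vanishes on the diagonal together with its differential. We will find a kernel bounded below by $c\,d^2$.

\subsection{One oscillation}
Let $a,b$ be real $\Gamma$-invariant functions of degree one. Let $\theta$ be a real function on $\cY$ with $D_e\theta=0$ near the supports of $a$ and $b$. For $\eta>0$ put $E=\exp(i\theta/\eta)$. Write
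\[
[f]=f(p)-f(q),\qquad\Delta=[\theta]/\eta,\qquad f_e=D_ef,\qquad f_j=D_jf .
\]
The function
\[
\kappa=\eta\operatorname{Im}\Big(\overline{[D_e(aE)]}\,[D_j(bE)]-\overline{[D_j(aE)]}\,[D_e(bE)]\Big)
\]
is a kernel. The components of $U$ are the real and imaginary parts of $aE$ and $bE$.

\begin{lem}\label{lemosc}
With $h=D_e(ab\,\theta_j)$ we have
\begin{equation}\label{eqosc}
\kappa=\big(h(p)+h(q)\big)(1-\cos\Delta)+R\cos\Delta+\eta R'\sin\Delta,
\end{equation}
where $R,R'$ are smooth and independent of $\eta$, with $|R|\le Cd^2$ and $|R'|\le Cd$. Moreover $h(p)+h(q)-R$ vanishes unless both $p$ and $q$ lie in $\supp a\cup\supp b$.
\end{lem}
\begin{proof}
For real functions $f,g$ on $\cY$,
\begin{align*}
\operatorname{Re}\big(\overline{[fE]}[gE]\big)&=\big(fg(p)+fg(q)\big)(1-\cos\Delta)+[f][g]\cos\Delta,\\
\operatorname{Im}\big(\overline{[fE]}[gE]\big)&=\big(f(p)g(q)-f(q)g(p)\big)\sin\Delta .
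\end{align*}
We have $D_e(aE)=a_eE$ and $D_j(aE)=(a_j+ia\theta_j/\eta)E$, and likewise for $b$. Thus
\[
\kappa=\operatorname{Re}\Big(\overline{[a_eE]}[b\theta_jE]+\overline{[a\theta_jE]}[b_eE]\Big)
+\eta\operatorname{Im}\Big(\overline{[a_eE]}[b_jE]-\overline{[a_jE]}[b_eE]\Big).
\]
Since $D_e\theta_j=0$ on the supports, $h=a_eb\theta_j+a\theta_jb_e$. This gives \eqref{eqosc} with $R=[a_e][b\theta_j]+[a\theta_j][b_e]$. The last claim follows from the identity $fg(p)+fg(q)-[f][g]=f(p)g(q)+f(q)g(p)$.
\end{proof}

\subsection{Superposition}
By a partition of unity, write $A=\sum_lA_l$ as a finite sum with $A_l$ compactly supported, modulo dilations, in an open set $W_l\times V_l$. Here $W_l\subset\tY$ maps injectively to $\cY$, $V_l\subset S^{n-1}\times B$, and $W_l\times V_l$ has compact closure in $\cO$. Choose $\chi_l\in C_c^\infty(W_l)$ equal to $1$ near the projection of $\supp A_l$. For $(e,\lambda)\in V_l$ and $1\le j\le n$ set
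\[
b_l=\rho\chi_l,\qquad a_{l,j}=\frac{A_l\,D_j\theta}{\rho\,|D\theta|^2},\qquad\text{so that}\quad\sum_ja_{l,j}\,b_l\,D_j\theta=A_l .
\]
Both $a_{l,j}$ and $b_l$ have degree one.

Identify $W_l$ with its image in $\cY$. Then $a_{l,j}$ and $b_l$ become $\Gamma$-invariant functions. Multiplying $\theta_{e,\lambda}$ by a cutoff in $W_l$ that equals $1$ near $\supp\chi_l$, we regard it as a function on $\cY$. Let $\kappa_{l,j}$ be the kernel of Lemma \ref{lemosc} for these data. It depends smoothly on $(e,\lambda)$ and has compact support in $V_l$ in these variables. Define
\[
\kappa_\eta(p,q)=\sum_{l,j}\iint\kappa_{l,j}\,de\,d\lambda .
\]

\begin{lem}\label{lemeta}
There are $\eta,c>0$ with $\kappa_\eta\ge c\min\{1,d^2/\eta^2\}$ on $\cY\times\cY$.
\end{lem}
\begin{proof}
Otherwise there are $\eta_i\to0$ and $p_i\ne q_i$ such that, with $d_i=d(p_i,q_i)$,
\begin{equation}\label{eqcontra}
\limsup_{i\to\infty}\frac{\kappa_{\eta_i}(p_i,q_i)}{\min\{1,d_i^2/\eta_i^2\}}\le0 .
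\end{equation}
Pass to a subsequence with $p_i\to p$, $q_i\to q$ and $d_i/\eta_i\to t\in[0,\infty]$. If $p=q$, assume also that $(p_i-q_i)/d_i$ converges, in a chart, to a unit vector $v$. For fixed $l$, the functions $h$ of Lemma \ref{lemosc} sum over $j$ to $D_eA_l$. Summing then over $l$ reproduces the sums over $\Gamma$ in Lemma \ref{lemtr}.

\emph{Case 1: $t<\infty$.} Then $p=q$, and $\Delta=(d_i/\eta_i)(d\theta(v)+o(1))$ uniformly in $(e,\lambda)$. The last two terms of \eqref{eqosc} are $O(d_i^2)$. Hence
\[
\frac{\eta_i^2}{d_i^2}\,\kappa_{\eta_i}(p_i,q_i)\longrightarrow\frac{2H(p,tv)}{t^2},
\]
where for $t=0$ the right side means its limit as $t\downarrow0$. By \eqref{eqh2} it is positive, which contradicts \eqref{eqcontra}.

\emph{Case 2: $t=\infty$.} Write \eqref{eqosc} as
\[
\kappa_{l,j}=h(p_i)+h(q_i)-S\cos\Delta+O(\eta_i),\qquad S=h(p_i)+h(q_i)-R .
\]
We claim that $\iint S\cos\Delta\,de\,d\lambda\to0$. By Lemma \ref{lemosc} we may assume that $p_i,q_i\in\supp\chi_l$ for all $i$. Then $\Delta=\lambda\cdot(\phi_e(p_i)-\phi_e(q_i))/\eta_i$. As a function of $\lambda$, $S$ has compact support in $B$ and is bounded in $C^1$. Integration by parts gives
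\[
\Big|\int S\cos\Delta\,d\lambda\Big|\le C\min\Big\{1,\frac{\eta_i}{|\phi_e(p_i)-\phi_e(q_i)|}\Big\}.
\]
By Lemma \ref{lemph}(1), $\liminf|\phi_e(p_i)-\phi_e(q_i)|/d_i>0$ for almost every $e$. The claim follows by dominated convergence. So $\kappa_{\eta_i}(p_i,q_i)\to H_\infty(p)+H_\infty(q)$. By \eqref{eqh1} this is positive, which again contradicts \eqref{eqcontra}.
\end{proof}

\subsection{Proof of Lemma \ref{lempos}}
Fix $\eta$ as in Lemma \ref{lemeta}, so that $\kappa_\eta\ge c\,d^2$. A function $f$ on $\cY\times\cY$ that vanishes on the diagonal together with its differential satisfies $|f|\le C\|f\|_{C^2}\,d^2$. Among such functions, a lower bound by a positive multiple of $d^2$ is therefore stable under small $C^2$ perturbations.

The Riemann sums for the integral defining $\kappa_\eta$ are kernels, and they converge to $\kappa_\eta$ in $C^2$. So some kernel satisfies
\[
L(DU(p)-DU(q))\ge c\,d(p,q)^2 .
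\]
By Fact \ref{fctan}(1) and the same stability, we may take $U$ real analytic. Since $|L(X)|\le C|X|^2$, we get $|DU(p)-DU(q)|\ge c\,d(p,q)$, so $DU$ is an embedding. Since $DU$ is Lipschitz on $\cY$, a multiple of $L$ satisfies \eqref{eqsp}. \qed

\section{Building the integrands}\label{secint}
In this section $\cK\subset\R^{m\times n}$ is any compact real analytic submanifold without boundary, $L$ is a null Lagrangian satisfying \eqref{eqsp}, and $u:\R^n\to\R^m$ is a Lipschitz map with $Du\in\cK$ almost everywhere.

\subsection{Convex extension}
The next lemma is a version of the extension results in \cite{SY,MS}.
\begin{lem}\label{lemext}
There is $Q\in C_c^\infty(\R^{m\times n})$, real analytic near $\cK$, with $D^2Q\ge-\frac12I$, such that $F_1(X)=\frac12|X|^2+Q(X)$ satisfies $F_1=L$ and $DF_1=DL$ on $\cK$.
\end{lem}
\begin{proof}
Define
\begin{align*}
F_0(X)&=\max_{Y\in\cK}\big(L(Y)+DL(Y)(X-Y)+\tfrac12|X-Y|^2\big)\\
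&=L(X)+\max_{Y\in\cK}\big(\tfrac12|X-Y|^2-L(X-Y)\big).
\end{align*}
For $X\in\cK$, \eqref{eqsp} shows that the maximum is attained only at $Y=X$ and is nondegenerate. By the implicit function theorem, $F_0$ is real analytic near $\cK$, and $F_0=L$, $DF_0=DL$ on $\cK$.

The function $Q_0=F_0-\frac12|X|^2$ is a maximum of affine functions with bounded slopes, so it is convex and Lipschitz. Let $\chi$ be a cutoff equal to $1$ near $\cK$ and supported where $Q_0$ is analytic. Put $Q_1=\chi Q_0+(1-\chi)Q_0'$, where $Q_0'$ is a mollification of $Q_0$. Since $Q_0'\to Q_0$ in $C^2$ on $\supp\chi$, a fine mollification gives $D^2Q_1\ge-\frac14I$. Finally, multiply $Q_1$ by a standard cutoff at a large scale $R$. As $Q_1$ is Lipschitz, the new terms in the Hessian are $O(1/R)$.
\end{proof}

\begin{lem}\label{lemF}
The map $u$ is a minimizer for a regular integrand.
\end{lem}
\begin{proof}
Apply Fact \ref{fctan}(2) to $F_1$ and $\cK$. We get a real analytic $F$ with $\frac14I\le D^2F\le CI$ and $DF=DL$ on $\cK$. By Fact \ref{fctnl}, $DF(Du)=DL(Du)$ is divergence-free. By convexity, $u$ is a minimizer.
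\end{proof}

\subsection{The parametric integrand}
\begin{lem}\label{lemPsi}
There is $C$ such that, for all small $\sigma>0$, the graph of $\sigma u$ minimizes a $C$-elliptic norm $\Psi$ among integral currents. The norm $\Psi$ is real analytic away from $0$, and $\|\Psi-1\|_{C^1}\le C\sigma$ on the unit sphere.
\end{lem}
\begin{proof}
Split $\bigwedge_n\R^{n+m}=\R\oplus\R^{m\times n}\oplus W$ orthogonally, so that the graph of a linear map $X$ is spanned by $(1,X,\Min X)$. Here $\Min X$ lists, up to sign, the minors of $X$ of order at least two. Write $Z=(X,Z')\in\R^{m\times n}\oplus W$.

Let $\chi(Z)$ be a standard cutoff at a scale so large that $\chi=1$ near $\cK\times\{0\}$ and the Hessian of $\chi(Z)Q(X)$ is at least $-\frac34I$. Put
\[
Q_\sigma(Z)=\chi(Z/\sigma)\Big(1+\sigma^2F_1(X/\sigma)+\tfrac12|Z'-\Min X|^2-\sqrt{1+|Z|^2}\Big).
\]
By Taylor expansion, $\sigma^{-2}Q_\sigma(\sigma Z)\to\chi(Z)Q(X)$ in $C^2$ as $\sigma\to0$. So for small $\sigma$ we have $\|Q_\sigma\|_{C^1}\le C\sigma$, and on $\supp Q_\sigma$ the Hessian of $\sqrt{1+|Z|^2}+Q_\sigma$ lies between $\frac15I$ and $CI$. It follows that
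\[
\Psi_1(\zeta_0,Z)=|(\zeta_0,Z)|+|\zeta_0|\,Q_\sigma(Z/\zeta_0)
\]
is a smooth $C$-elliptic norm, with $C$ independent of $\sigma$. The second term is understood to be zero for $\zeta_0=0$.

For $X\in\sigma\cK$, the norm $\Psi_1$ is real analytic near $(1,X,\Min X)$, and at that point
\begin{equation}\label{eqjet}
\partial_X\Psi_1=DL(X),\qquad\partial_{Z'}\Psi_1=0 .
\end{equation}
The lines through these points meet the unit sphere in a compact real analytic submanifold $S$. Cut off $\Psi_1$ near the origin and apply Fact \ref{fctan}(2) with this $S$. Restrict the result to the unit sphere, take its even part, and extend it homogeneously. A sufficiently good approximation gives a norm $\Psi$ with the stated bounds that is real analytic away from $0$ and still satisfies \eqref{eqjet}.

We now calibrate the graph. Let $\zeta(x)=(1,\sigma Du,\Min(\sigma Du))$. Regard $\omega=D\Psi(\zeta(x))$ as a bounded measurable $n$-form on $\R^n_x\times\R^m_y$ that is independent of $y$. By convexity and homogeneity,
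\[
\omega(\zeta)\le\Psi(\zeta)\ \text{ for all }\zeta,\qquad\omega(\zeta(x))=\Psi(\zeta(x)).
\]
By \eqref{eqjet}, there is a bounded function $f(x)$ with
\[
\omega=f\,dx_1\wedge\dots\wedge dx_n+\sum_{\alpha,i}DL(\sigma Du)^\alpha_i\;dx_1\wedge\dots\wedge dx_{i-1}\wedge dy_\alpha\wedge dx_{i+1}\wedge\dots\wedge dx_n .
\]
By Fact \ref{fctnl}, $\omega$ is closed. Its mollifications $\omega_\e$ in $x$ are smooth and closed, and they satisfy $\omega_\e\le\Psi$.

Let $T$ be the graph of $\sigma u$ over a ball, and let $T'$ be a compactly supported integral current with $\partial T'=\partial T$. Since $\omega_\e\to\omega$ boundedly for almost every $x$,
\[
\int\Psi(\vec T)\,d\|T\|=\lim_{\e\to0}T(\omega_\e)=\lim_{\e\to0}T'(\omega_\e)\le\int\Psi(\vec T')\,d\|T'\| .\qedhere
\]
\end{proof}

\section{Wrap up the proof}\label{secwrap}
\subsection{Theorems \ref{thmm} and \ref{thmc}}
Assume $\dim_H\Lambda<n-2$, and take $U,L,\cK$ from Lemma \ref{lempos}. Define
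\[
u(x)=U[\mathrm{id},x,1]\ \text{ for }x\in\R^n\setminus\Lambda,\qquad u=0\ \text{ on }\Lambda .
\]
Off $\Lambda$, the map $u$ is real analytic and $Du\in\cK$. By Lemma \ref{lemrho}, $|u|\le C\dist(\cdot,\Lambda)$. So $u$ is Lipschitz on $\R^n$. Since $\Lambda$ is a null set, Lemmas \ref{lemF} and \ref{lemPsi} apply.

It remains to show that every $z\in\Lambda$ is singular. Choose $x_1,x_2\in\Omega$ in different $\Gamma$-orbits. The sets $\cY_i=\{p\in\cY:\xi(p)\in\Gamma x_i\}$ are compact and disjoint. As $DU$ is injective, $DU(\cY_1)$ and $DU(\cY_2)$ are a positive distance apart. On the orbit $\Gamma x_i$, the gradient $Du$ takes values in $DU(\cY_i)$, and both orbits accumulate at $z$. Hence $Du$ has no limit at $z$. Thus $u$ is not $C^1$ near $z$, and the graph of $\sigma u$ is not a $C^1$ submanifold near $(z,0)$. This proves Theorem \ref{thmc} and the implication $(1)\Rightarrow(2)$ of Theorem \ref{thmm}.

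Conversely, for a smooth uniformly convex integrand with bounded Hessian, the singular set of a minimizer has $\mathcal H^{n-p}$ measure zero for some $p>2$; see \cite{Gi} and the introduction of \cite{MS}. This gives $(2)\Rightarrow(1)$, and also the upper bound in Theorem \ref{thmd}.

\subsection{Theorem \ref{thmd}}
Write a given number in $[0,n-2)$ as $j+\alpha$, where $j$ is an integer with $0\le j\le n-3$ and $0\le\alpha<1$. There is an infinite convex cocompact Fuchsian group whose limit set $\Lambda$ has dimension $\alpha$. For $\alpha=0$, take a cyclic group. For $\alpha>0$, take a group generated by reflections in three disjoint circles orthogonal to a common circle. In this family the limit set is a Cantor set, and its dimension varies continuously over $(0,1)$ \cite{Mc}.

Extend the group to $\R^{n-j}\cup\{\infty\}$, with $\infty\notin\Lambda$. Since $\alpha<1\le n-j-2$, the construction above gives $u,\cK,L$ in dimension $n-j$. Regard $u$ as a map on $\R^{n-j}\times\R^j$ that is independent of the last $j$ variables, and append $j$ zero columns to the matrices in $\cK$. Then \eqref{eqsp} still holds, so Lemmas \ref{lemF} and \ref{lemPsi} apply. The singular set is $\Lambda\times\R^j$, which has dimension $j+\alpha$.

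\section{Discussions}\label{secdisc}
\subsection{The area integrand}
The convergence to area in Theorem \ref{thmc} is in $C^1$, with uniform ellipticity. We do not claim convergence in $C^2$. The graphs in that theorem have small Lipschitz constant, and by Allard's theorem \cite{WA} area-minimizing graphs of this kind are smooth. So our examples cannot be area-minimizing. They do show that a proof excluding fractal singular sets for area in analytic metrics cannot rest on analyticity and ellipticity alone. It must use a finer property of area, such as the monotonicity formula.

\subsection{Open cases}
The following questions are not answered here.
\begin{itemize}
\item Can an area-minimizing integral current in a real analytic metric, in particular in Euclidean space, have a singular set of non-integer dimension?
\item How small can the target dimension $m$ be in Theorem \ref{thmm}? The Riemann sums in Section \ref{secpos} give no useful bound.
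\end{itemize}

\end{document}
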